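\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cR{{\mathcal R}}
\newcommand\cX{{\mathcal X}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\NS{NS}
\DeclareMathOperator\Km{Km}
\DeclareMathOperator\vol{vol}

\begin{document}

\title[Lagrangian foliations of full measure]{Lagrangian foliations of full measure on hyperk\"ahler manifolds}
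\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hyperk\"ahler manifolds; Lagrangian foliations; Levi-flat submanifolds; Small divisors.}

\begin{abstract}
We study hyperk\"ahler manifolds of dimension $2n\ge4$ that are of $K3^{[n]}$ type or of generalized Kummer type. Under an explicit condition on the periods, satisfied by almost every member of each locally complete polarized family, we construct a holomorphic Lagrangian foliation on an open subset of full measure. Every leaf is isomorphic to $\C^n$ and is dense in a real torus of dimension $3n$. The main tool is a persistence theorem for such tori that requires no Diophantine condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact hyperk\"ahler manifold of dimension $2n$. The \emph{hyperk\"ahler SYZ conjecture} attaches a Lagrangian fibration of $X$ to every non-zero integral class that is nef and isotropic. For manifolds of $K3^{[n]}$ type and of generalized Kummer type this is a theorem (see~\cite{Mat}); for recent work on the general case, see~\cite{EM,OAI}. A fibration, however, survives only along a hypersurface in the deformation space, and a general $X$, projective or not, has none. This leaves the problem of finding what remains of the integrable system on a general~$X$.

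For K3 surfaces, Koike and Uehara found a substitute for elliptic fibrations \cite{Ko,KU1,KU2}. They glued surfaces containing a family of real three-dimensional tori, each foliated by dense entire curves. Lequen~\cite{Le} deduced that almost every K3 surface contains such tori. These results rest on Arnold's linearization theorem and hence on a Diophantine condition. Hilbert schemes of these surfaces give examples of higher dimension, but they are again confined to a hypersurface. To our knowledge, not even one such torus was known on a general deformation when $n\ge2$.

Here we solve the problem for both infinite series of hyperk\"ahler manifolds. We show that if the periods of $X$ avoid a countable union of real hypersurfaces, then $X$ is foliated by Lagrangian copies of $\C^n$ outside a closed set of measure zero (Theorem~\ref{MainTh}). This applies to projective manifolds of Picard number one, for instance to the variety of lines on almost every cubic fourfold.

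The analytic part of the proof is a theorem of KAM type (Theorem~\ref{Persistence}). The closest earlier result is due to Chen, Filip, Sun, Tosatti, and Zhang~\cite{CFSTZ}, who construct a foliation near an anticanonical elliptic curve of self-intersection zero in a surface. They use the holomorphic $2$-form to obtain a fixed point problem whose linear operator is bounded regardless of small divisors. Our fixed point problem is a version of theirs in several variables. When $n\ge2$, the equations for the leaves are overdetermined, and the fixed point solves only some of them. We derive the others from the rank of the symplectic form, by an estimate in the manner of Kuranishi. For compact Lagrangian submanifolds the corresponding stability statement is Voisin's theorem~\cite{Vo}.

To pass from small deformations to a given $X$, we move its period by the monodromy group while keeping track of a round part of the K\"ahler cone. This idea is Verbitsky's~\cite{Ve2}; monodromy orbits are also the basis of~\cite{Le}. We use only a unipotent subgroup, so that the key density statement is Kronecker's theorem. The subgroup fixes an isotropic sublattice, and this is what allows us to glue the resulting foliations.

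\begin{remark*}
We start from resolutions of quotients of complex tori, so the argument says nothing about O'Grady's two deformation types. We also do not claim that the complex structure near our tori is linearizable.
\end{remark*}

\subsection{Conventions}
A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold whose space of holomorphic $2$-forms is spanned by a symplectic form $\Omega$. We write $q$ for the Beauville--Bogomolov--Fujiki bilinear form. Volumes are taken with respect to $(\Omega\wedge\overline\Omega)^n$. The base of a Kuranishi family is a small ball, and we identify the cohomology groups of its fibers. For $a,b\in\C^n$ we set $a\cdot b:=\sum a_jb_j$.

\section{Main Results}

Let $X$ be a hyperk\"ahler manifold of dimension $2n\ge4$, of $K3^{[n]}$ type or of generalized Kummer type. The form $q$ has signature $(3,20)$ or $(3,4)$, respectively. In both cases $H^2(X,\Q)$ contains three-dimensional isotropic subspaces.

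\subsection{Periods}
\begin{Definition}
A three-dimensional isotropic subspace $\Lambda\subset H^2(X,\Q)$ \emph{has dense periods} if $q(\Omega,\Lambda\cap H^2(X,\Z))$ is dense in $\C$. We call $X$ \emph{non-resonant} if such a subspace exists.
\end{Definition}

Consider the $\Q$-linear map
\begin{equation}\label{Delta}
\Delta:\textstyle\bigwedge^2H^2(X,\Q)\to\R,\qquad
x\wedge y\mapsto\Im\bigl(\overline{q(\Omega,x)}\,q(\Omega,y)\bigr).
\end{equation}
By Kronecker's theorem, three vectors generate a dense subgroup of $\R^2$ if and only if their three pairwise determinants are linearly independent over $\Q$. Thus $\Lambda$ has dense periods if and only if $\Delta$ is injective on $\bigwedge^2\Lambda$.

\begin{Lemma}\label{Generic}
Let $h\in H^2(X,\Z)$ be ample or zero. Among the small deformations of $X$ on which $h$ stays of type $(1,1)$, the resonant ones lie in a countable union of proper real-analytic subsets.
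\end{Lemma}
\begin{proof}
Fix $\Lambda$. A non-zero element of $\bigwedge^2\Lambda$ is of the form $x\wedge y$ with $x,y$ independent. If $\Delta(x\wedge y)$ vanishes identically, then $q(\Omega,x)$ and $q(\Omega,y)$ satisfy a constant real linear relation, because a real-valued meromorphic function is constant. The periods of these deformations span $h^\perp\otimes\C$. Hence a non-zero vector of $\Lambda_\R$ is a multiple of $h$, which is impossible.
\end{proof}

\subsection{The foliation}
\begin{Theorem}\label{MainTh}
Assume that $X$ is non-resonant. Then there are a connected open set $U\subset X$, whose complement has measure zero, and a non-singular holomorphic Lagrangian foliation of $U$ with the following properties.

\noindent{\rm(a)} Every leaf is biholomorphic to $\C^n$.

\noindent{\rm(b)} The closure in $X$ of every leaf is a real-analytic torus of dimension $3n$ contained in~$U$.

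\noindent{\rm(c)} Each of these tori has a neighborhood in which the leaves are the orbits of a free holomorphic symplectic action of $\C^n$, and their closures are the fibers of a proper pluriharmonic submersion onto a domain in $\R^n$.
\end{Theorem}

\begin{Remark}
(a) The varieties of lines on cubic fourfolds form a locally complete polarized family of $K3^{[2]}$ type~\cite{BD}. By Lemma~\ref{Generic} the theorem applies to almost all of them.

\noindent(b) Every leaf is Zariski dense in $X$. Indeed, its closure is locally given by $\Im P_1=\dots=\Im P_n=0$, where the $P_j$ are part of a holomorphic coordinate system.

\noindent(c) After a hyperk\"ahler rotation the leaves become special Lagrangian. No assumption on the K\"ahler class is needed.
\end{Remark}

\subsection{Tubes}
Let $M$ be a lattice of rank $3n$, and set $T:=M_\R/M$. A \emph{frame} is an $\R$-linear isomorphism $(p,z):M_\R\to\R^n\times\C^n$. It defines a constant complex $2$-form $\sigma:=\sum dp_j\wedge dz_j$ on $T$. We call the frame \emph{rational} if $\Ker p$ is spanned by vectors of $M$. We call it \emph{irrational} if $\Ker p$ maps injectively onto a dense subgroup of $T$.

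\begin{Definition}
Let $Y$ be a holomorphic symplectic manifold of dimension $2n$, and let $B\subset\R^n$ be a domain with coordinates $r_j$. A \emph{tube} in $Y$ over $B$ with frame $(p,z)$ is a real-analytic open embedding $\iota:T\times B\to Y$ such that the forms $\iota_*(dp_j+i\,dr_j)$ are holomorphic and their common kernel is Lagrangian.
\end{Definition}

The image of a tube carries a holomorphic Lagrangian foliation. Its leaves are the images of the cosets of $\Ker p$ in the tori $T\times\{r\}$. The basic example is the \emph{linear tube}
\[
U(B):=\{(P,Z)\in\C^{2n}/(p,z)(M):\ \Im P\in B\},
\]
with the form $\sum dP_j\wedge dZ_j$ and with $\iota(x,r)=(p(x)+ir,z(x))$.

\begin{Lemma}\label{Leaves}
The leaves of a tube are the orbits of a locally free holomorphic symplectic action of $\C^n$. If the frame is rational, they are compact complex tori. If it is irrational, the action is free and the closures of the leaves are the tori $\iota(T\times\{r\})$.
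\end{Lemma}
\begin{proof}
Consider the vector fields symplectically dual to the closed forms $\iota_*(dp_j+i\,dr_j)$. As the foliation is Lagrangian, they commute and form a basis of its tangent bundle. They are complete, because each leaf lies in a compact torus. This gives the action. For an irrational frame the leaves are simply connected, so the stabilizers are trivial. The other claims are immediate.
\end{proof}

Let $\cX\to S$ be a holomorphic submersion onto a ball centered at $0$, with a holomorphic family of symplectic forms $\Omega_t$ on the fibers $X_t$. Suppose that $(X_0,\Omega_0)$ contains a linear tube $U(B)$ as an open subset, where $B$ is convex. Moving a torus $T\times\{r\}$ into the nearby fibers, we obtain classes $[\Omega_t]|_T\in H^2(T,\C)$.

\begin{Theorem}\label{Persistence}
Assume that the frame of $U(B)$ extends to a continuous family of frames $(p_t,z_t)$ whose forms $\sigma_t$ satisfy
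\begin{equation}\label{Hyp}
[\Omega_t]|_T=[\sigma_t].
\end{equation}
Let $B'\Subset B$ be a domain. Then for all $t$ near $0$ there is a tube $\iota_t:T\times B'\to X_t$ with frame $(p_t,z_t)$, where $\iota_0$ is the given linear tube. The map $t\mapsto\iota_t$ is continuous in the uniform $C^1$ topology at $t=0$ and at every $t$ whose frame is irrational.
\end{Theorem}

We prove this in Section~\ref{PERSISTENCE}. No arithmetic condition is imposed for the existence of~$\iota_t$.

\subsection{The plan of proof of Theorem~\ref{MainTh}}
Let $A$ be the oriented torus $\R^4/\Z^4$ with a compatible invariant complex structure. According to the type of $X$, denote by $X(A)$ either the Hilbert scheme $\Km(A)^{[n]}$ of the Kummer surface or the generalized Kummer manifold $K_n(A)$. From now on $\cX\to S$ is the Kuranishi family of $X(A)$, except in Section~\ref{PERSISTENCE}. In Section~\ref{MODELS} we define a three-dimensional isotropic subspace $\Lambda_A\subset H^2(X(A),\Q)$ and prove the following

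\begin{Proposition}\label{Model}
{\rm(a)} $X(A)$ contains a linear tube $U(B)$ of full measure, where $B$ is an open simplex. The classes in $\Lambda_A$ restrict to zero on $T$.

\noindent{\rm(b)} The family $\cX\to S$ admits frames $(p_t,z_t)$ as in Theorem~\ref{Persistence}.

\noindent{\rm(c)} The frame $(p_t,z_t)$ is irrational if $\Lambda_A$ has dense periods on $X_t$. It is rational if $\Lambda_A$ contains a non-zero class of type $(1,1)$ on $X_t$.

\noindent{\rm(d)} $\Lambda_A\otimes\R$ contains a non-zero nef class of $X(A)$.
\end{Proposition}

Thus a deformation close to $X(A)$ is almost filled by a tube. The next theorem, proved in Section~\ref{DEGENERATION}, says that $X$ itself is arbitrarily close to some $X(A)$.

\begin{Theorem}\label{Degeneration}
Assume that $X$ is non-resonant. Then there are a torus $A$, points $t_k\to0$ of $S$, and isomorphisms $f_k:X\to X_{t_k}$ such that $f_k^*\Lambda_A$ is independent of $k$ and has dense periods.
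\end{Theorem}

It remains to compare the tubes obtained for different $k$. This is done in Section~\ref{COMPARISON}.

\begin{Proposition}\label{Comparison}
For $j=1,2$, let $U_j\subset X_{t_j}$ be the image of the tube given by Theorem~\ref{Persistence} for a domain $B_j\Subset B$. Assume that $\Lambda_A$ has dense periods on $X_{t_1}$, and let $f:X_{t_1}\to X_{t_2}$ be an isomorphism with $f^*\Lambda_A=\Lambda_A$. Then the foliations of $U_1$ and $f^{-1}(U_2)$ agree on the intersection.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{MainTh}]
Take $A$, $t_k$, and $f_k$ from Theorem~\ref{Degeneration}. By Proposition~\ref{Model}(a) there are domains $B_k\Subset B$ with $\vol U(B_k)>(1-2^{-k})\vol X(A)$. For $t$ in a neighborhood $S_k$ of $0$, Theorem~\ref{Persistence} gives a tube in $X_t$ over $B_k$ of volume greater than $(1-2^{-k})\vol X_t$. After passing to a subsequence we have $t_k\in S_k$. Let $U_k\subset X$ be the preimage of this tube under $f_k$, and set $U:=\bigcup_{k\ge1}U_k$.

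The set $U$ has full measure. It is connected, since the $U_k$ are connected and any two of them meet. By Proposition~\ref{Comparison} their foliations glue. A leaf of $U_k$ is relatively compact in $U_k$, so it is open and closed in the leaf of $U$ containing it; hence it is a leaf of $U$. The frames are irrational by Proposition~\ref{Model}(c), and properties (a)--(c) follow from Lemma~\ref{Leaves}. The submersion in~(c) is the projection $U_k\to B_k$.
\end{proof}

\section{Persistence of tubes}\label{PERSISTENCE}

This section contains the proof of Theorem~\ref{Persistence}. We pull $\Omega_t$ back to a domain in the complexification of $T$, bring it to a normal form, and then correct the coordinates $p_j$.

\subsection{The complexified torus}
Set $T_\C:=M_\C/M\simeq(\C^\times)^{3n}$. A point $\theta\in T_\C$ has a well-defined imaginary part in $M_\R$. Given a frame, extend $p$, $z$, and $w:=\bar z$ from $M_\R$ to $M_\C$ by $\C$-linearity. Then $(p,z,w)$ are linear coordinates on $M_\C$, and $\sigma$ becomes a holomorphic form on $T_\C$.

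For a compact convex $K\subset M_\R$ with non-empty interior, set $D(K):=\{\theta:\Im\theta\in K\}$. Let $\cA(K)$ be the Banach algebra of series
\[
f=\sum_{k\in2\pi M^\vee}f_ke^{ik(\theta)},\qquad
\|f\|_K:=\sum_k|f_k|\max_{\eta\in K}e^{-k(\eta)}<\infty.
\]
For vector-valued series, $|f_k|$ denotes the Hermitian norm. If $K$ lies in the interior of $K'$ and $f$ is holomorphic near $D(K')$, then
\begin{equation}\label{Norms}
\sup_{D(K)}|f|\le\|f\|_K\le C(K,K')\sup_{D(K')}|f|.
\end{equation}
The second inequality holds because $|f_k|e^{-k(\eta)}\le\sup_{D(K')}|f|$ for all $\eta\in K'$.

Each $k$ is real on $M_\R$, so it has the form
\[
k=c\cdot p+a\cdot z+\bar a\cdot w,\qquad c\in\R^n,\quad a=a(k)\in\C^n.
\]
Define an operator $\cR$ on $\cA(K)^n$ by
\begin{equation}\label{Riesz}
(\cR h)_k:=\frac{a\cdot h_k}{|a|^2}\,a\quad\text{if }a\ne0,\qquad
(\cR h)_k:=0\quad\text{if }a=0.
\end{equation}
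For $n=1$ this is the Beurling transform along the leaves.

\begin{Lemma}\label{Bounded}
We have $\|\cR\|\le1$ for every frame. For fixed $h$, the element $\cR h$ depends continuously on the frame at every irrational frame.
\end{Lemma}
\begin{proof}
The Cauchy--Schwarz inequality gives $|(\cR h)_k|\le|h_k|$. If the frame is irrational, then no $k\ne0$ vanishes on $\Ker p$, so $a(k)\ne0$. Thus each coefficient in~\eqref{Riesz} is continuous at this frame, and dominated convergence applies.
\end{proof}

Let $\eta_t:\R^n\to M_\R$ be the linear map with $p_t(\eta_t(r))=r$ and $z_t(\eta_t(r))=0$. Fix a domain $B''$ with $B'\Subset B''\Subset B$. Choose compact convex sets $K_0\supset\dots\supset K_5$, each in the interior of the preceding one, such that $p_0(K_0)\subset B$ and the interior of $K_5$ contains $\eta_0(\overline{B''})$. Write $D_j:=D(K_j)$.

Below we use the coordinates given by the frame $(p_t,z_t)$ and often omit the index~$t$. An object is called \emph{small} if it tends to zero uniformly as $t\to0$.

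\subsection{A normal form}
Let $\Phi_0:=(p_0,z_0):D_0\to U(B)\subset X_0$. Clearly $\Phi_0^*\Omega_0=\sigma_0$.

\begin{Lemma}\label{NormalForm}
For $t$ near $0$ there are a map $\Phi_t$ to $X_t$ and a small $\C^n$-valued function $H_t$, both holomorphic near $D_3$ and continuous in $t$, such that $\Phi_0$ is as above and
\[
\Phi_t^*\Omega_t=\sigma_t+d(H_t\cdot dw).
\]
\end{Lemma}
\begin{proof}
\emph{Step 1.} The interior $D_0^\circ$ is a logarithmically convex Reinhardt domain in $(\C^\times)^{3n}$, so it is Stein. By Siu's theorem~\cite{Si}, a closed Stein submanifold of a complex manifold has a Stein neighborhood. Take such a neighborhood of the graph of $\Phi_0$ in $D_0^\circ\times\cX$. Its projection to $D_0^\circ\times S$ is a submersion, so by Cartan's Theorem~B the coordinate vector fields of $S$ lift holomorphically. Following the flows of these lifts one after another, we extend $\Phi_0$ to maps $\Phi'_t:D_1\to X_t$ that are holomorphic in $(t,\theta)$.

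\emph{Step 2.} The closed form $(\Phi'_t)^*\Omega_t-\sigma_t$ is small on $D_1$. Expand it as $\sum\beta_ke^{ik(\theta)}$. We have $\beta_0=0$ by~\eqref{Hyp}, and $k\wedge\beta_k=0$ by closedness. For $k\ne0$ choose a bounded family of vectors $v_k\in M_\R$ with $k(v_k)=1$. Then $\beta_k=k\wedge(v_k\lrcorner\,\beta_k)$, and hence
\[
(\Phi'_t)^*\Omega_t=\sigma+d\lambda,\qquad
\lambda:=-i\sum_{k\ne0}(v_k\lrcorner\,\beta_k)e^{ik(\theta)}.
\]
The form $\lambda$ is small on $D_2$ by~\eqref{Norms}.

\emph{Step 3.} We apply Moser's method along the distribution $E:=\{dw=0\}$. For $s\in[0,1]$ the form $\sigma^s:=\sigma+s\,d\lambda$ is non-degenerate on $E$. So there is a unique holomorphic vector field $\xi_s$ tangent to $E$ such that $\xi_s\lrcorner\,\sigma^s+\lambda$ vanishes on $E$. It is small, so its flow $\psi_s$ maps a neighborhood of $D_3$ into $D_2$. We have $\psi_s^*dw=dw$ and
\[
\psi_1^*\sigma^1-\sigma=d\int_0^1\psi_s^*(\xi_s\lrcorner\,\sigma^s+\lambda)\,ds.
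\]
The integral is a small $1$-form vanishing on $E$, that is, a form $H\cdot dw$. Set $\Phi_t:=\Phi'_t\circ\psi_1$. All three steps are continuous in $t$, and $\lambda=0$ for $t=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{Persistence}}
\emph{Step 1. The fixed point.} For $u\in\cA(K_4)^n$ close to zero set
\[
\chi_u(\theta):=\theta+\sum_ju_j(\theta)\frac\partial{\partial p_j},\qquad
h(u):=H\circ\chi_u=\sum_{m\in\Z_{\ge0}^n}\frac{\partial_p^mH}{m!}\,u^m.
\]
By the Cauchy estimates and~\eqref{Norms}, there are $C_0,\delta>0$ independent of $t$ such that
\[
\|\partial_p^mH/m!\|_{K_4}\le C_0\,\delta^{-|m|}\sup_{D_3}|H|.
\]
Hence on the ball $\|u\|_{K_4}\le\delta/2$ the map $h$ has small norm and small Lipschitz constant. By Lemma~\ref{Bounded}, for $t$ near $0$ the map $F_t:=\cR\circ h$ sends this ball to itself with Lipschitz constant at most $1/2$. Its fixed point $u=u_t$ is small. Moreover,
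\[
\|u_{t'}-u_t\|_{K_4}\le2\,\|F_{t'}(u_t)-F_t(u_t)\|_{K_4},
\]
so by the same lemma $u_t$ is continuous at each $t$ whose frame is irrational.

Write $h$ for $h(u)$, and set $\Psi:=\Phi_t\circ\chi_u$ and $\tau:=\Psi^*\Omega_t$. Then
\[
\tau=\sigma+d(u\cdot dz+h\cdot dw),
\]
and $\tau-\sigma$ is small on $D_5$. Our goal is to show that $\tau$ vanishes on the distribution $\{dp=0\}$.

\emph{Step 2. An equality of norms.} The $k$-th Fourier coefficient of the restriction of $\tau$ to $\{dp=0\}$ is
\[
i(a\cdot dz+\bar a\cdot dw)\wedge(u_k\cdot dz+h_k\cdot dw).
\]
It vanishes if $a=0$. Otherwise set $s:=(a\cdot h_k)/|a|^2$ and $R:=h_k-s\bar a$. Then $a\cdot R=0$, and $u_k=sa$ because $u=\cR h$. So the coefficient equals
\[
i(a\cdot dz+\bar a\cdot dw)\wedge(R\cdot dw).
\]
It follows that the restriction of $\tau$ has the form
\[
\sum_{j,l}A_{jl}\,dz_j\wedge dw_l+\sum_{j<l}C_{jl}\,dw_j\wedge dw_l,
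\]
with no terms $dz_j\wedge dz_l$. Lagrange's identity gives
\[
\sum_{j<l}|\bar a_jR_l-\bar a_lR_j|^2=|a|^2|R|^2-|a\cdot R|^2=\sum_{j,l}|a_jR_l|^2.
\]
Put $|A|^2:=\sum_{j,l}|A_{jl}|^2$ and $|C|^2:=\sum_{j<l}|C_{jl}|^2$. By Parseval's formula,
\begin{equation}\label{Parseval}
\int_{T+i\eta}|C|^2=\int_{T+i\eta}|A|^2\qquad\text{for all }\eta\in K_5.
\end{equation}

\emph{Step 3. The rank condition.} The form $\tau$ is pulled back from $X_t$, so its rank is at most $2n$. On $D_5$ it is close to $\sigma$, which is non-degenerate on $\{dw=0\}$. Thus the rank is exactly $2n$, the map $\Psi$ is a submersion, and $\Ker\tau=\Ker d\Psi$ has a basis
\[
e_j=\partial_{w_j}+\sum_mx_{mj}\,\partial_{z_m}+\sum_my_{mj}\,\partial_{p_m}
\]
with small matrices $x$ and $y$. Extend $C_{jl}$ by antisymmetry. The equations $\tau(e_j,\partial_{z_l})=0$ and $\tau(e_j,\partial_{w_l})=0$ read
\begin{align*}
A_{lj}&=\sum_my_{mj}\,\tau(\partial_{p_m},\partial_{z_l}),\\
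-C_{jl}&=\sum_mx_{mj}A_{ml}+\sum_my_{mj}\,\tau(\partial_{p_m},\partial_{w_l}).
\end{align*}
The matrix $\tau(\partial_{p_m},\partial_{z_l})$ is close to the identity, so the first equation gives $|y|\le2|A|$. The matrices $x$ and $\tau(\partial_{p_m},\partial_{w_l})$ are small, so the second gives $|C|\le\frac12|A|$ on $D_5$ for $t$ near $0$. Comparing with~\eqref{Parseval}, we obtain $A=C=0$, and then $y=0$.

\emph{Step 4. The tube.} Since $y=0$, the forms $dp_j$ vanish on $\Ker d\Psi$. So locally $p_j=P_j\circ\Psi$ for holomorphic functions $P_j$ on $X_t$ with independent differentials. Their common kernel is the image of $\{dp=0\}$, and it is Lagrangian because $A=C=0$. Set
\[
\iota_t(\vartheta,r):=\Psi(\vartheta+i\eta_t(r)),\qquad(\vartheta,r)\in T\times B''.
\]
This map is real-analytic and tends to $\iota_0$ in the $C^1$ topology as $t\to0$. Hence its restriction to $T\times B'$ is an open embedding for $t$ near $0$. Since $\iota_t^*dP_j=dp_j+i\,dr_j$, it is a tube. The continuity statement follows from Step~1 and the Cauchy estimates.\qed

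\section{Tubes in resolutions of torus quotients}\label{MODELS}

\subsection{Cohomology of $X(A)$}
For the $K3^{[n]}$ type, let $L:=\Z^n$ and let $W$ be the group of signed permutations. For the Kummer type, let $L\subset\Z^{n+1}$ be the lattice of vectors with zero sum and let $W$ be the symmetric group on $n+1$ letters. In both cases $L$ carries the standard scalar product, and there is a bimeromorphic morphism
\[
\pi:X(A)\to(A\otimes L)/W,
\]
which is an isomorphism over the image of the locus where $W$ acts freely.

For a constant $2$-form $\beta$ on $A$, denote by $\beta_L$ its tensor product with the scalar product of $L$. This is a $W$-invariant $2$-form on $A\otimes L$. Descending its class and pulling back by $\pi$, we get a map $\mu:H^2(A,\Q)\to H^2(X(A),\Q)$. We recall the following facts from~\cite{Be}. The map $\mu$ is a morphism of Hodge structures, and $q(\mu\beta,\mu\beta')=c\int_A\beta\wedge\beta'$ with $c>0$. The orthogonal complement $N$ of its image is spanned by the classes of the exceptional divisors of $\pi$. If $\Omega_A$ is a holomorphic symplectic form on $A$, then $(\Omega_A)_L$ induces the symplectic form of $X(A)$.

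Let $x_1,\dots,x_4$ be the coordinates on $\R^4$, and let $A':=\R^3/\Z^3\subset A$ be the subtorus $x_4=0$. Set
\[
\Lambda_A:=\mu\bigl(dx_4\wedge H^1(A,\Q)\bigr),\qquad
\Lambda'_A:=\mu\bigl(\textstyle\bigwedge^2\langle dx_1,dx_2,dx_3\rangle_\Q\bigr).
\]
These subspaces are isotropic and dual to each other, and
\begin{equation}\label{Decomp}
H^2(X(A),\Q)=\Lambda_A\oplus\Lambda'_A\oplus N.
\end{equation}
Define $\rho:H^2(X(A),\Q)\to H^2(A',\Q)$ by $\rho(\mu\beta+\nu):=\beta|_{A'}$, where $\nu\in N$. For a constant $1$-form $\xi$ on $A'$ we have
\begin{equation}\label{Pairing}
q\bigl(v,\mu(dx_4\wedge\xi)\bigr)=\pm c\int_{A'}\xi\wedge\rho(v),
\end{equation}
with a sign depending only on the orientations.

\subsection{Proof of Proposition~\ref{Model}}
(a) There is a unique complex linear function $p'$ on $\R^4$ with $\Im p'=x_4$. Choose a complex linear $z'$ with $\Omega_A=dp'\wedge dz'$. Then $(p',z')$ identifies $\R^3$ with $\R\times\C$. Tensoring with $L$ and choosing an orthonormal basis of $L_\R$, we get a frame $(p,z)$ on $M:=\Z^3\otimes L$. We have $T=A'\otimes L$, and
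\[
G:=(\R^4/\Z^3)\otimes L=\C^{2n}/(p,z)(M),\qquad(\Omega_A)_L=\sum dP_j\wedge dZ_j.
\]

The affine Weyl group $L\rtimes W$ acts on $G$ with quotient $(A\otimes L)/W$, and the map $\Im P:G\to L_\R$ is equivariant. Let $B\subset L_\R$ be an open alcove; it is a simplex. The group acts simply transitively on the alcoves, and their union has full measure. Hence $U(B)$ embeds into $X(A)$ as an open set of full measure that misses the exceptional divisors. It follows that
\begin{equation}\label{Restr}
v|_T=\rho(v)_L\qquad\text{for all }v\in H^2(X(A),\C).
\end{equation}
In particular, $\Lambda_A$ restricts to zero.

(b) View $\rho([\Omega_t])$ as a constant complex $2$-form on $\R^3$. Its real and imaginary parts are independent for $t=0$, and hence for $t$ near $0$. Their kernels are then distinct lines, and the form vanishes on the plane that they span. Let $p'_t$ be a real linear equation of this plane. Then $\rho([\Omega_t])=dp'_t\wedge dz'_t$ for some $z'_t$. We can choose $(p'_t,z'_t)$ continuously in $t$, starting from $(p',z')$. Tensoring with $L$ gives frames $(p_t,z_t)$, and~\eqref{Hyp} follows from~\eqref{Restr}.

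(c) By~\eqref{Pairing}, the subspace $\Lambda_A$ has dense periods on $X_t$ exactly when the values of $dp'_t\wedge dz'_t$ on $\bigwedge^2\Z^3$ are dense in $\C$. Suppose that $p'_t(m)=0$ for a non-zero $m\in\Z^3$. Then the values on the rank two subgroup $m\wedge\Z^3$ lie on the line $\R z'_t(m)$, so density fails. Thus in the dense case $p'_t$ is injective on $\Z^3$. In particular, it is not proportional to a rational form, so $\Ker p'_t$ embeds densely into $A'$. Both properties survive tensoring with $L$.

Now suppose that $\mu(dx_4\wedge\xi)$ has type $(1,1)$ for a rational $\xi\ne0$. Then $\xi\wedge dp'_t\wedge dz'_t=0$ by~\eqref{Pairing}. Since $\xi$ is real, it is proportional to $dp'_t$, and the frame is rational.

(d) The class $\mu(i\,dp'\wedge d\bar p')$ is a non-zero element of $\Lambda_A\otimes\R$. The form $(i\,dp'\wedge d\bar p')_L$ is constant and semipositive. Near any point of $A\otimes L$ it has a quadratic potential invariant under the stabilizer of that point. So our class contains a positive current with continuous local potentials. Such a class is nef by Richberg's regularization.\qed

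\section{Degeneration to a torus quotient}\label{DEGENERATION}

We turn to Theorem~\ref{Degeneration}. The complex structures $A$ on the oriented torus $\R^4/\Z^4$ form a connected family. They correspond to the lines spanned by constant forms $\Omega_A$ with $\Omega_A^2=0$ and $\Omega_A\wedge\overline\Omega_A>0$. By parallel transport we identify all the groups $H^2(X(A),\Z)$ with one lattice $V$, so that $\mu$ and~\eqref{Decomp} do not depend on $A$. We write $\Lambda$ and $\Lambda'$ for $\Lambda_A$ and $\Lambda'_A$.

A \emph{marking} of $X$ is a parallel transport operator $H^2(X,\Z)\to V$. The monodromy group $\Gamma\subset O(V)$ acts on the markings. Denote by $\cK\subset\cC\subset H^{1,1}(X,\R)$ the K\"ahler cone and the positive cone. We use the following results.

\noindent(i) $\Gamma$ has finite index in $O(V)$ \cite{Ma1,Ma2}.

\noindent(ii) A parallel transport operator between two hyperk\"ahler manifolds that preserves the Hodge structures preserves the positive cones. If it takes some K\"ahler class to a K\"ahler class, it is induced by an isomorphism. This is Verbitsky's Torelli theorem~\cite{Ve1} in the form of \cite[Theorem~1.3 and Section~4]{Ma1}.

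\noindent(iii) A class in $\cC$ is K\"ahler if and only if it is positive on every rational curve \cite{Bo,Hu}.

\noindent(iv) If $P$ is a parabolic subgroup of a connected non-compact simple linear Lie group $G$, then all orbits of a lattice of $G$ on $G/P$ are dense \cite[Lemma~8.5]{Mo}.

\subsection{The choice of a marking}
Call an isotropic line $\R\alpha\subset H^{1,1}(X,\R)$ \emph{round} if for some $\varepsilon>0$ we have
\begin{equation}\label{Horoball}
\{\kappa\in\cC:\ q(\kappa,\alpha)^2<\varepsilon\,q(\kappa,\kappa)\}\subset\cK.
\end{equation}
The next lemma is essentially contained in the erratum to~\cite{Ve2}.

\begin{Lemma}\label{Round}
If $X$ is non-resonant, there is a non-empty open set of isotropic lines in $H^{1,1}(X,\R)$ all of which are round.
\end{Lemma}
\begin{proof}
The group $q(\Omega,H^2(X,\Z))$ has rank at least three, so $\NS(X)$ does not span $H^{1,1}(X,\R)$. Choose a non-zero $e\in H^{1,1}(X,\R)$ orthogonal to $\NS(X)$. It has degree zero on all curves, so $(\cK+\R e)\cap\cC=\cK$ by~(iii). The cone $\cC$ contains no affine line. Hence the open cone $\cK+\R e$ contains non-zero points $\alpha$ of the boundary of $\cC$. As $\varepsilon\to0$, the rays in the left-hand side of~\eqref{Horoball} tend uniformly to the ray of $\alpha$. So every such $\alpha$ spans a round line.
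\end{proof}

Let $\cG$ be the manifold of three-dimensional isotropic subspaces of $H^2(X,\R)$. It is diffeomorphic to the manifold of orthonormal $3$-frames in $\R^{b_2-3}$, and it is connected because $b_2\ge7$. The space $H^{1,1}(X,\R)$ has codimension two and signature $(1,b_2-3)$. Therefore it meets each member of $\cG$ in a line. This line depends continuously on the point of $\cG$, and every isotropic line of $H^{1,1}(X,\R)$ arises in this way.

\begin{Lemma}\label{Marking}
If $X$ is non-resonant, it has a marking for which $\Lambda$ has dense periods and the line $\Lambda_\R\cap H^{1,1}(X,\R)$ is round.
\end{Lemma}
\begin{proof}
Write the map~\eqref{Delta} as $\sum c_j\Delta_j$, where the $\Delta_j$ are rational and the real numbers $c_j$ are linearly independent over $\Q$. Let $\cG'$ be the set of $E\in\cG$ such that the $\Delta_j$ have no common non-trivial zero on $\bigwedge^2E$. A rational member of $\cG$ has dense periods if and only if it belongs to $\cG'$. The complement of $\cG'$ is real algebraic, and it is a proper subset by assumption. So $\cG'$ is open and dense.

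By Lemma~\ref{Round}, there is a non-empty open subset of $\cG'$ whose members meet $H^{1,1}(X,\R)$ in round lines. Start with any marking. By~(i) and~(iv), this open set meets the orbit $\Gamma\Lambda_\R$. Changing the marking by an element of $\Gamma$ gives the claim.
\end{proof}

\subsection{Moving the period}
Fix such a marking and regard the class of $\Omega$ as a vector in $V_\C$.

\begin{Lemma}\label{Kronecker}
There are a torus $A$ and elements $\gamma_k\in\Gamma$ fixing $\Lambda$ pointwise such that $\gamma_k\Omega\to\mu(\Omega_A)$.
\end{Lemma}
\begin{proof}
For $\lambda\in\Lambda$ and $\nu\in\Lambda\oplus N$ consider the Eichler transvection
\[
E_{\lambda,\nu}(v):=v+q(v,\lambda)\nu-q(v,\nu)\lambda-\tfrac12q(\nu,\nu)q(v,\lambda)\lambda.
\]
It is an isometry fixing $\Lambda$ pointwise, and $E_{\lambda,m\nu}=E_{\lambda,\nu}^m$. By~(i) it belongs to $\Gamma$ once $\nu$ is replaced by a suitable multiple. Write $\Omega=a+b+g$ according to~\eqref{Decomp}. Transvections change neither $b$ nor the numbers $q(\Omega,\lambda)=q(b,\lambda)$.

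\emph{Step 1.} Choose a basis $\lambda_i$ of $\Lambda\cap V$ and a basis $\nu_j$ of $N$ such that all $E_{\lambda_i,\nu_j}$ lie in $\Gamma$. The element $E_{\lambda_i,\nu_j}$ adds $q(\Omega,\lambda_i)\nu_j$ to $g$. Since $\Lambda$ has dense periods, these vectors generate a dense subgroup of $N_\C$. We thus find products $\gamma_k$ of transvections with
\[
\gamma_k\Omega=a_k+b+g_k,\qquad g_k\to0.
\]

\emph{Step 2.} Write $b=b^1+ib^2$. The vectors $b^1,b^2\in\Lambda'_\R$ are independent, again because the periods are dense. Hence the real linear map
\[
\ell:a^1+ia^2\mapsto\bigl(q(a^j,b^l)+q(a^l,b^j)\bigr)_{j,l=1,2}
\]
from $\Lambda_\C$ to symmetric $2\times2$ matrices is surjective, and $\dim_\R\Ker\ell=3$. The Gram matrix of the real and imaginary parts of $\gamma_k\Omega$ does not depend on $k$. So the sequence $\ell(a_k)$ is bounded.

For $\lambda,\lambda'\in\Lambda$, the transvection $E_{\lambda,\lambda'}$ preserves $g_k$ and adds $q(b,\lambda)\lambda'-q(b,\lambda')\lambda$ to $a_k$. This formula defines a linear map $\bigwedge^2\Lambda_\R\to\Ker\ell$. It is injective, since a non-zero bivector in three dimensions cannot be annihilated by two independent covectors. Hence it is bijective, and elements of $\Gamma$ translate $a_k$ by a full lattice in $\Ker\ell$. Modifying $\gamma_k$ by them, we make $a_k$ bounded.

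\emph{Step 3.} A subsequence of $\gamma_k\Omega$ now converges to a vector of $\Lambda_\C\oplus\Lambda'_\C$, which we write as $\mu(\Omega_A)$. Passing to the limit in the Gram matrix gives $\Omega_A^2=0$ and $\Omega_A\wedge\overline\Omega_A>0$. So $\Omega_A$ defines a complex torus $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Degeneration}]
Take $A$ and $\gamma_k$ from Lemma~\ref{Kronecker}. By the local Torelli theorem~\cite{Be}, for large $k$ there are points $t_k\to0$ of $S$ such that $H^{2,0}(X_{t_k})$ is spanned by $\gamma_k\Omega$.

Let $\alpha$ span $\Lambda_\R\cap H^{1,1}(X,\R)$, and choose $\varepsilon$ as in~\eqref{Horoball}. Since $\gamma_k\alpha=\alpha$, the class $\alpha$ is orthogonal to $\mu(\Omega_A)$. Thus it also spans $\Lambda_\R\cap H^{1,1}(X(A),\R)$. By Proposition~\ref{Model}(d) we may choose its sign so that it is nef on $X(A)$.

Let $\kappa_0$ be a K\"ahler class on $X(A)$. For $s>0$ the class $\kappa:=\kappa_0+s\alpha$ is K\"ahler. As $s\to\infty$, the number $q(\kappa,\alpha)$ is a positive constant, while $q(\kappa,\kappa)\to\infty$. Fix $s$ with $q(\kappa,\alpha)^2<\varepsilon\,q(\kappa,\kappa)$. By the Kodaira--Spencer stability theorem there are K\"ahler classes $\kappa_k\to\kappa$ on $X_{t_k}$.

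The map $\gamma_k^{-1}:H^2(X_{t_k},\Z)\to H^2(X,\Z)$ is a parallel transport operator preserving the Hodge structures, and it fixes $\alpha$. So for large $k$ the class $\gamma_k^{-1}\kappa_k$ lies in the left-hand side of~\eqref{Horoball} and is therefore K\"ahler. By~(ii) we have $\gamma_k^{-1}=f_k^*$ for an isomorphism $f_k:X\to X_{t_k}$. Finally, $f_k^*\Lambda_A=\Lambda$ has dense periods by Lemma~\ref{Marking}.
\end{proof}

\section{Comparison of tubes}\label{COMPARISON}

We prove Proposition~\ref{Comparison} by approximating both foliations by foliations with compact leaves. We need a theorem of Greb, Lehn, and Rollenske \cite[Theorem~4.1]{GLR}: \emph{a non-projective hyperk\"ahler manifold of dimension $2n$ containing a Lagrangian complex torus has algebraic dimension $n$.}

\begin{proof}[Proof of Proposition~\ref{Comparison}]
\emph{Step 1.} By the local Torelli theorem, the family $\cX\to S$ is universal at each of its points. So $f$ extends to isomorphisms $f_s:X_s\to X_{\varphi(s)}$, holomorphic in $s$ near $t_1$, with $\varphi(t_1)=t_2$ and $f_s^*\Lambda_A=\Lambda_A$. Theorem~\ref{Persistence} gives a tube over $B_1$ in $X_s$ and a tube over $B_2$ in $X_{\varphi(s)}$. Transport the second one to $X_s$, and denote the two images by $U_{1,s}$ and $U_{2,s}$. The frames at $t_1$ and $t_2$ are irrational by Proposition~\ref{Model}(c). Hence both families of tubes are continuous at $s=t_1$ in the $C^1$ topology.

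\emph{Step 2.} We claim that there are points $s$ arbitrarily close to $t_1$ such that $\NS(X_s)_\Q$ is a line in $\Lambda_A$. Let $\alpha$ span $(\Lambda_A\otimes\R)\cap H^{1,1}(X_{t_1},\R)$, and take $\alpha'\in\Lambda_A$ close to $\alpha$. Some real isometry close to the identity sends $\alpha$ to $\alpha'$. Therefore the hypersurface in $S$ on which $\alpha'$ has type $(1,1)$ passes close to $t_1$. The periods of any open piece of this hypersurface span $(\alpha')^\perp\otimes\C$. So $\NS(X_s)_\Q=\Q\alpha'$ at its very general point $s$.

\emph{Step 3.} Fix such an $s$. The manifold $X_s$ is not projective, because $q(\alpha',\alpha')=0$. By Proposition~\ref{Model}(c) and Lemma~\ref{Leaves}, the leaves of $U_{1,s}$ and $U_{2,s}$ are Lagrangian complex tori. By the theorem quoted above, $X_s$ carries $n$ algebraically independent meromorphic functions $g_1,\dots,g_n$. Since $X_s$ is compact, their differentials are independent on a dense open set.

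Let $F$ be a leaf of either tube that is not contained in the polar divisor of $g_j$. The class of this divisor lies in $\Lambda_A$, so it restricts to zero on $F$ by Proposition~\ref{Model}(a). As $F$ is compact and K\"ahler, the divisor does not meet $F$, and $g_j$ is constant on $F$. Thus on a dense open subset of either tube the tangent space to the foliation is $\bigcap_j\Ker dg_j$. It follows that the two foliations agree on $U_{1,s}\cap U_{2,s}$.

\emph{Step 4.} Let $x\in U_1\cap f^{-1}(U_2)$. Let $s$ tend to $t_1$ through the points of Step~2, and choose $x_s\in X_s$ tending to $x$. By Step~1, eventually $x_s\in U_{1,s}\cap U_{2,s}$, and the tangent spaces to the two foliations at $x_s$ converge to those at $x$. They are equal at $x_s$ by Step~3, so they are equal at $x$.
\end{proof}

\end{document}
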